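# CANTOR DECONFINEMENT FOR TILTED INTEGER-VALUED INTERFACES IN THREE AND MORE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and almost every tilt, the integer-valued Gaussian interface at sufficiently high temperature is shown to be massless: its scaling limit on dyadic tori is a Gaussian free field. The stiffness matrix is the Hessian of the surface tension. The external fields which select such tilts have density close to one, so the devil's staircase is incomplete. The same results hold for weakly pinned Frenkel–Kontorova models at any positive temperature. The proof uses a multiscale expansion with finitely many counterterms, in which smooth reblocking controls the small divisors.

## 1. Introduction and main results

**1.1)** The discrete Gaussian model is the lattice free field restricted to integer values. In dimension two and at high temperature it is delocalized [12], for any tilt [20], and at zero tilt it scales to a Gaussian free field [4]. Gaussian limits for tilted two-dimensional interfaces at low temperature are obtained in [16].

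In dimension $d\ge3$ the integer constraint is a relevant perturbation. Göpfert and Mack [13] proved that the flat interface in $d=3$ is massive even at very high temperature, and deduced confinement for the dual $U(1)$ gauge theory. Rigidity of sloped height functions in $d\ge3$ is studied in [2]. Gaussian limits are known for real-valued gradient models [7], [19], [1], [8], but these are invariant under all vertical translations, and the integer constraint destroys that symmetry.

An irrational tilt is expected to restore the symmetry at large distances. Fradkin, Huse, Moessner, Oganesyan and Sondhi [10], working with the height representation of quantum dimer models, predicted that rational tilts lock, while for weak locking the irrational ones stay massless on a set of nearly full measure. They called this *Cantor deconfinement*; see also [17], [22].

The obstacle to a proof is a small divisor problem. The classical zero-temperature analogue belongs to KAM theory [18], [14], and for fermions small divisors have been treated by renormalization group methods [5]. Here the field is unbounded, and it takes resonant slopes on arbitrarily large regions. To our knowledge no Gaussian scaling limit was known for the discrete Gaussian model in $d\ge3$, at any tilt. We prove the massless part of the prediction for this model.

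Let $\Lambda=(\mathbb Z/n\mathbb Z)^d$ and $\omega\in n^{-1}\mathbb Z^d$. Consider heights $h:\mathbb Z^d\to\mathbb R$ with $h(x+ne_i)=h(x)+n\omega_i$ and $h(0)\in[0,1)$. We denote by $\langle\cdot\rangle_{n,\omega}$ the expectation for

$$\frac1{Z_n(\omega)}\exp\Big(-\frac\beta2\sum_{x\in\Lambda}|\nabla h(x)|^2\Big)\prod_{x\in\Lambda}\lambda(dh(x)).\tag{1.1}$$

Here $\nabla$ is the forward difference gradient and $\lambda$ is a positive $1$-periodic measure with $\lambda([0,1))=1$. With $\hat\lambda_k$ its Fourier coefficients, the small parameter is

$$\varepsilon=\sum_{k\ne0}|\hat\lambda_k|\,e^{-k^2/(d\beta)}.\tag{1.2}$$

For the discrete Gaussian model $\lambda=\sum_{m\in\mathbb Z}\delta_m$, and $\varepsilon\to0$ as $\beta\to0$. For the Frenkel–Kontorova (lattice sine-Gordon) model $\lambda\propto e^{-zV(h)}dh$, with $V$ bounded and periodic, and $\varepsilon\to0$ as $z\to0$ at any fixed $\beta$.

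**1.2)** Write $\|\cdot\|$ for the $\ell^\infty$ distance to $\mathbb Z^d$.

**Definition 1.** *$M(\gamma)$ is the set of $\omega\in\mathbb R^d$ such that*

$$\|k2^s\omega\|\ge\frac{\gamma}{ks}\qquad\text{for all integers }k,s\ge1.\tag{1.3}$$

This set is closed and $\mathbb Z^d$-periodic, with density at least $1-2(2\gamma)^d$ (Appendix A1). Thus almost every tilt belongs to some $M(\gamma)$.

Put $\omega_N=2^{-N}\lfloor2^N\omega\rfloor$. For real $f\in C^\infty(\mathbb R^d/\mathbb Z^d)$ and $n=2^N$, let $f_N$ be the function $n^{-1-d/2}f(x/n)$ minus its mean on $\Lambda$.

**Theorem 1.** *Fix $d\ge3$, $\beta_0>0$ and $\gamma,\eta\in(0,\frac12)$. There is $\varepsilon_0>0$ with the following property. If $\beta\le\beta_0$, $\varepsilon\le\varepsilon_0$ and $\omega\in M(\gamma)$, there is a symmetric matrix $a=a(\omega)$, with $|a-\beta I|\le\eta\beta$, such that for every $f$*

$$\lim_{N\to\infty}\log\Big\langle\exp\sum_{x\in\Lambda}f_N(x)\big(h(x)-\omega_N\cdot x\big)\Big\rangle_{2^N,\omega_N}=\frac12\sum_{m\in\mathbb Z^d\setminus\{0\}}\frac{|\hat f(m)|^2}{4\pi^2\,m\cdot am}.\tag{1.4}$$

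In particular there is no screening. The Fourier transform of $\mathrm{Cov}(\nabla_1h(0),\nabla_1h(x))$ vanishes at $0$, while by (1.4) its value at $2\pi e_1/n$ tends to $1/a_{11}$. Hence $\sum_x|x|\,|\mathrm{Cov}(\nabla_1h(0),\nabla_1h(x))|$ grows at least linearly in $n$.

Define the surface tension by

$$\sigma(\omega)=\liminf_{N\to\infty}\big(-2^{-Nd}\log Z_{2^N}(\omega_N)\big).$$

The upper limit would serve equally well.

**Theorem 2.** *Under the same assumptions there is $\mu(\omega)\in\mathbb R^d$ such that, for all $\omega'\in\mathbb R^d$,*

$$\Big|\sigma(\omega')-\sigma(\omega)-\mu(\omega)\cdot(\omega'-\omega)-\frac\beta2|\omega'-\omega|^2\Big|\le\frac{\eta\beta}2|\omega'-\omega|^2.\tag{1.5}$$

*At $\omega$ the function $\sigma$ has a second order Taylor expansion with Hessian $a(\omega)$. The set $\mu(M(\gamma))$ is closed and $\beta\mathbb Z^d$-periodic, with density at least $(1-\eta)^d(1-2(2\gamma)^d)$.*

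The devil's staircase is the map sending an external field $\mu$ to the minimizers of $\sigma(\omega')-\mu\cdot\omega'$. By (1.5), the field $\mu(\omega)$ selects exactly the tilt $\omega$. So the fraction of fields which select a massless tilt tends to one as $\varepsilon\to0$.

**1.3)** We first smooth the constraint by an on-site Gaussian convolution, as in [4]. Let $\Delta=\nabla^*\nabla\ge0$, $b=\sqrt\beta$ and $\rho=1/(8d)$. To each integer *charge* $k$ we associate $\kappa=2\pi k/b$. Set

$$u(z)=\sum_{k\neq0}\hat\lambda_ke^{-\rho\kappa^2/2}e^{i\kappa z},\qquad\text{so that}\qquad|u(z)|\le\varepsilon\,e^{(\operatorname{Im}z)^2/\rho}.\tag{1.6}$$

The bound follows from $\rho\kappa^2/4\ge k^2/(d\beta)$.

A *field* is a function $\varphi:\mathbb Z^d\to\mathbb R$ whose increments $\varphi(x+ne_i)-\varphi(x)$ are constants in $b\mathbb Z$. A *counterterm* is a real local polynomial

$$v(\varphi,x)=v_0+\sum_{1\le|\alpha|\le r}v_\alpha\nabla^\alpha\varphi(x)+\tfrac12\nabla\varphi(x)\cdot q\nabla\varphi(x),\qquad r=\lfloor d/2\rfloor+1,\tag{1.7}$$

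with $q$ symmetric. We write $\mathbf v=(v_{e_1},\dots,v_{e_d})$. For $|q|\le\frac12$ define, on periodic functions of mean zero,

$$\Gamma=\Delta+(1-\rho\Delta)\nabla^*q\nabla,\qquad G=(1-\rho\Delta)\Gamma^{-1}.\tag{1.8}$$

Let $n=2^{N'}$ with $N'\ge N$. Let $\phi_0$ be centred Gaussian with covariance $G$, and let $\theta$ be independent and uniform on $[0,b)$. For a field $g$ set

$$W_{N,N'}(g)=\mathbb E\prod_{x\in\Lambda}e^{v(\varphi,x)}\big(1+u(\varphi(x)+b\,\omega_N\cdot x)\big)\Big|_{\varphi=\theta+\phi_0+g}.\tag{1.9}$$

Two identities, proved in Appendix A2, hold for every such counterterm. For $\omega'\in n^{-1}\mathbb Z^d$ and $t=b(\omega'-\omega_N)$,

$$Z_n(\omega')=c_n(v)\,e^{-n^dP(\omega')}\,W_{N,N'}(t\cdot x),\qquad P(\omega')=\tfrac\beta2|\omega'|^2+\mathbf v\cdot t+\tfrac12t\cdot qt,\tag{1.10}$$

where $c_n(v)>0$ does not depend on $\omega'$ or $\lambda$. For $N'=N$ and $\tilde f_N=(1-\rho\Delta)^{-1}f_N$,

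$$\big\langle e^{b(f_N,h-\omega_N\cdot x)}\big\rangle_{n,\omega_N}=e^{\frac12(\tilde f_N,G\tilde f_N)-\frac\rho2(f_N,\tilde f_N)}\,\frac{W_{N,N}(\Gamma^{-1}f_N)}{W_{N,N}(0)}.\tag{1.11}$$

The plan is to choose $v$ so that $W$ becomes negligible at large scales. Let $\ell_0$ be the least power of $2$ which is at least $100d$. Given a large number $J$, let $L_j$ be the least power of $2$ which is at least $(j+J)^{16}$. Put

$$\ell_{j+1}=L_j\ell_j,\qquad j_N=\max\{j:4\ell_j\le2^N\}.$$

**Proposition 1.** *Let $J$ be large, depending only on $d$. There is $C_*=C_*(d,J,\gamma,\beta_0)$ such that the following holds if $\beta\le\beta_0$, $C_*\varepsilon\le\frac12$ and $\omega\in M(\gamma)$. For all large $N$ there are counterterms $v^{(N)}$, with $|\mathbf v^{(N)}|,|q^{(N)}|\le C_*\varepsilon$, for which $W_{N,N}(g_N)\to1$ whenever the $g_N$ are real, periodic and*

$$\sup_N\sum_{|\alpha|\le3d+2}2^{2N|\alpha|}\sum_{x\in\Lambda}|\nabla^\alpha\nabla g_N(x)|^2<\infty.\tag{1.12}$$

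**Proposition 2.** *With the same counterterm $v^{(N)}$, let $N'\ge N$ and $j\le j_N$. If $t\in b2^{-N'}\mathbb Z^d$ and $|t|\le\ell_j^{-d/2}$, then*

$$2^{-N'd}\,|\log W_{N,N'}(t\cdot x)|\le\mathfrak e_j:=5\,\ell_j^{-d}L_j^{-d-1}.\tag{1.13}$$

**1.4)** *Proof of Theorems 1 and 2.* Let $P_N$ be the polynomial in (1.10) for $v^{(N)}$. Apply (1.10) and (1.13) to the pairs $(N,N')$ and $(N',N')$. They show that $P_N-P_{N'}$ has oscillation at most $4\mathfrak e_j$ on the points of $2^{-N'}\mathbb Z^d$ lying within $\ell_j^{-d/2}/b$ of both $\omega_N$ and $\omega_{N'}$.

Consequently the difference of two limit points of $(P_N)$ has oscillation $o(\ell_j^{-d})$ on the ball of radius $\ell_j^{-d/2}/b$ about $\omega$. It has degree at most two, so it is constant. Hence $\mathbf v^{(N)}\to\mathbf v$ and $q^{(N)}\to q$. Define

$$a=\beta(I+q),\qquad\mu(\omega)=\beta\omega+b\mathbf v.$$

On functions of mean zero $\Gamma\ge\Delta/2\ge8n^{-2}$. Also $\sum_x|\nabla^\alpha f_N|^2=O(n^{-2-2|\alpha|})$. Therefore $g_N=\Gamma^{-1}f_N$ satisfies (1.12), the ratio in (1.11) tends to $1$, and $(f_N,\tilde f_N)\to0$. By dominated convergence in Fourier space,

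$$(\tilde f_N,G\tilde f_N)\to\sum_{m\ne0}\frac{|\hat f(m)|^2}{4\pi^2\,m\cdot(I+q)m}.$$

Replacing $f$ by $f/b$ gives Theorem 1.

Now let $t=b(\omega'-\omega)$. If $\ell_{j+1}^{-d/2}\le|t|<\ell_j^{-d/2}$, letting $N=N'\to\infty$ in (1.10) and (1.13) gives

$$\big|\sigma(\omega')-\sigma(\omega)-\mu(\omega)\cdot(\omega'-\omega)-\tfrac12t\cdot(I+q)t\big|\le2\mathfrak e_j\le10|t|^2/L_j.$$

This is the Taylor expansion. It also gives (1.5) for $|t|<\ell_0^{-d/2}$, if $J$ is large and then $\varepsilon$ is small.

For larger $t$ use (1.10) with $v=0$. Here $c_n(0)$ is the partition function of the real Gaussian model, and $|u|\le\varepsilon$ on the real axis. Thus $\sigma$ is finite and $\sigma(\omega')-\frac\beta2|\omega'|^2$ has oscillation at most $4\varepsilon$. The left side of (1.5) is then at most $4\varepsilon+C_*\varepsilon|t|$, which is less than $\eta|t|^2/2$ for small $\varepsilon$.

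Adding two copies of (1.5), we obtain for $\omega,\omega'\in M(\gamma)$

$$(\mu(\omega)-\mu(\omega'))\cdot(\omega-\omega')\ge(1-\eta)\beta|\omega-\omega'|^2.$$

So $\mu$ is injective, and its inverse has Lipschitz constant at most $1/((1-\eta)\beta)$. The map $\mu$ is continuous, since it is locally bounded and (1.5) determines it and passes to limits. Finally, $\sigma-\frac\beta2|\cdot|^2$ is $\mathbb Z^d$-periodic, so $\mu(\omega+m)=\mu(\omega)+\beta m$ for $m\in\mathbb Z^d$. The assertions on $\mu(M(\gamma))$ follow. ∎

From now on $C,C_0,c_0,c_*$ depend only on $d$, and $J$ is large. All bounds are uniform in $|q|\le\frac12$ and $N'\ge N$. Scales satisfy $j\le j_N$, with $j<j_N$ when a step $j\to j+1$ is involved.

## 2. Multiscale decomposition and polymer expansion

We use the polymer framework of [7], [6]. The finite range decomposition by polynomials follows [3], [4], and the recursive large field weights follow [1]. We prove the versions that we need.

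**2.1)** A *$j$-block* is a cube $z+[0,\ell_j)^d\subset\Lambda$ with $z\in\ell_j\mathbb Z^d$. A *$j$-polymer* $X$ is a union of $j$-blocks, and $|X|$ is their number. Distances are in $\ell^\infty$. Two polymers *touch* if their distance is at most $1$; this defines connected components.

Let $X^+$ be the $\ell_j/4$-neighbourhood of $X$, and let $\hat X$ be the union of the blocks touching $X$. For a periodic vector field $w$ and any $X\subset\Lambda$, set

$$H_j^X(w)=\sum_{x\in X}\sum_{|\alpha|\le3d+2}\ell_j^{2|\alpha|}|\nabla^\alpha w(x)|^2.$$

**Lemma 1.** *There are translation invariant covariances $G_j$ on periodic functions of mean zero, and $S_j$ on all periodic functions, such that $G_0=G$ and $G_j=S_j+G_{j+1}$ on functions of mean zero. Each $S_j$ is the periodization of a kernel of range at most $\ell_{j+1}/8$, which is independent of $n$ and continuous in $q$.*

*Let $\phi_j$ and $\zeta_j$ be centred Gaussian with covariances $G_j$ and $S_j$. For every $j$-polymer $X$,*

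$$H_j^\Lambda(\nabla G_j^{1/2}z)\le C|z|^2,\qquad\mathbb E\,H_j^X(\nabla\phi_j)\le C|X|,\qquad\mathbb E\,e^{c_0H_j^X(\nabla\phi_j)}\le2^{|X|}.\tag{2.1}$$

*The same bounds hold for $S_j$ and $\zeta_j$.*

*Proof.* The operator $\Gamma$ has range at most $2$, and $\Delta/2\le\Gamma\le3\Delta/2\le6d$. Let $s=4d+2$ and

$$\Psi_m(6d\sin^2\vartheta)=\Big(\frac{\sin m\vartheta}{m\sin\vartheta}\Big)^{2s}.$$

This defines a polynomial of degree $s(m-1)$ with $\Psi_m(0)=1$. On $[0,6d]$ we have $0\le\Psi_m(y)\le C(1+m^2y)^{-s}$, and $\Psi_{m'}\le\Psi_m$ if $m$ divides $m'$. With $m_j=\ell_j/\ell_0$, take

$$G_j=G\,\Psi_{m_j}(\Gamma),\qquad S_j=(1-\rho\Delta)\,\frac{\Psi_{m_j}(\Gamma)-\Psi_{m_{j+1}}(\Gamma)}{\Gamma}.$$

The quotient is a nonnegative polynomial in $\Gamma$, so the range of $S_j$ is at most $2sm_{j+1}\le\ell_{j+1}/8$.

At nonzero momenta the symbols satisfy $S_j\le G_j$ and

$$\Delta G_j\,(1+\ell_j^2\Delta)^{3d+2}\le C(1+\ell_j^2\Delta)^{-d}.$$

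The right side is bounded, and its average over momenta is at most $C\ell_j^{-d}$. This gives the first two bounds. For the third, use $\mathbb Ee^R\le e^{2\mathbb ER}$, valid for a quadratic form $R$ in standard Gaussian variables with eigenvalues in $[0,\frac14]$. ∎

**2.2)** Put $\nu_j=j+J$ and $A_j=L_j^{d+1}$. Then $\nu_{j+1}\le2\nu_j$, $L_{j+1}\le2L_j$ and $A_{j+1}\le CA_j$. Define

$$|\xi|_{j,X}=\nu_j^{-1}\max_{x\in X^+}\ \max_{1\le|\alpha|\le2d+3}\ell_j^{d/2+|\alpha|-1}|\nabla^\alpha\xi(x)|.\tag{2.2}$$

Suppose that $X$ is a $j$-polymer, $U$ is a $(j+1)$-polymer and $X^+\subset U^+$. Then

$$\text{the term of order }|\alpha|\text{ in }|\xi|_{j,X}\text{ is at most }2L_j^{1-d/2-|\alpha|}\,|\xi|_{j+1,U}.\tag{2.3}$$

For a block $B$, the oscillation of $\xi$ on $B^+$ is at most $\varpi_j|\xi|_{j,B}$, where $\varpi_j=2d\,\nu_j\ell_j^{1-d/2}$. Since $d\ge3$, $\varpi_j$ decays faster than exponentially. Set

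$$\delta_j=\delta\,(j+1)^{-2},\qquad\tau_j=\sum_{i\ge j}\delta_i,$$

with $\delta\ge\sqrt{\beta_0}$ so large that $\varpi_j\le\delta_j/2$ for all $j$. One more lower bound on $\delta$ is imposed in §4.1.

We next define the weights. Applying the one-dimensional Sobolev inequality in each coordinate gives

$$\max_{B^+}|f|^2\le C\ell_j^{-d}\sum_{\alpha\in\{0,1\}^d}\ell_j^{2|\alpha|}\sum_{B^+}|\nabla^\alpha f|^2.$$

Hence there is $c_*$ such that $\sum_{B\subset X}|\varphi|_{j,B}^2\le c_*\nu_j^{-2}H_j^{X^+}(\nabla\varphi)$.

For a $(j+1)$-polymer $U$, let $U^*$ be the union of the $j$-blocks contained in its $\ell_{j+1}/10$-neighbourhood. Define $Q_0^X=c_*\nu_0^{-2}H_0^{X^+}$ and

$$\tilde Q_j^X(w)=\sup_z\Big[Q_j^X(w+\nabla S_j^{1/2}z)-\tfrac12|z|^2\Big],\qquad Q_{j+1}^U=\tilde Q_j^{U^*}+c_*\nu_{j+1}^{-2}H_{j+1}^{U^+}.\tag{2.4}$$

**Lemma 2.** *These are finite quadratic forms, increasing in the polymer, and $Q_j^X\le\tilde Q_j^X$. The form $Q_j^X$ is additive over the components of $X$, and depends only on $w$ within distance $\ell_j/3$ of $X$. Moreover*

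$$Q_j^X\le CJ^{-1}H_j^{\hat X},\qquad\mathbb E\,e^{2Q_j^X(\nabla\phi_j)}\le2^{|X|},\qquad\mathbb E\,e^{Q_j^X(w+\nabla\zeta_j)}\le2^{|X|}e^{\tilde Q_j^X(w)}.\tag{2.5}$$

This is proved in Appendix A3.

Call a complex periodic function $\psi$ *$(j,X)$-admissible* if $|\psi|_{j,X}<1$ and $|\operatorname{Im}\psi|<\tau_j$ on $X^+$.

**Definition 2.** *An activity of scale $j$ assigns to each nonempty connected $j$-polymer $X$ a function $K(X,\xi)$ of $\xi=\varphi+\psi$, where $\varphi$ is a field and $\psi$ is $(j,X)$-admissible. This function is holomorphic in $\psi$ and real for real $\xi$. It depends only on $\xi(x)\bmod b$ and $\nabla\xi(x)$ for $x\in X^+$, and satisfies*

$$K(X+z,\xi)=K\big(X,\xi(\cdot+z)+b\,\omega_N\cdot z\big),\qquad z\in\ell_j\mathbb Z^d.\tag{2.6}$$

*Its norms are*

$$\|K(X)\|_j=\sup_{\varphi,\psi}|K(X,\varphi+\psi)|\,e^{-Q_j^X(\nabla\varphi)},\qquad\|K\|_j=\max_B\sum_{X\supset B}A_j^{|X|}\|K(X)\|_j,$$

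*where the sum is over connected $X$.*

Extend $K$ multiplicatively over components, with $K(\emptyset)=1$. Let $\Xi(K,\varphi)=\sum_XK(X,\varphi)$, summed over all $j$-polymers.

**2.3)** Small polymers are passed to the next scale through a smooth partition of unity. The smoothness is what will make oscillating sums small.

Fix a nonnegative $\chi\in C_c^\infty((-\frac1{20},\frac{21}{20})^d)$ whose integer translates sum to $1$. For a $j$-block $B$ and a $(j+1)$-block $U$, with lowest corners $z_B$ and $z_U$, put $\chi(B,U)=\chi((z_B-z_U)/\ell_{j+1})$, periodized. For a connected $j$-polymer $Y$ define weights $\chi(Y,U)$ as follows.

- If $|Y|\le L_j/100$, then $\chi(Y,U)=|Y|^{-1}\sum_{B\subset Y}\chi(B,U)$ when $U$ is a block.
- If $|Y|>L_j/100$, then $\chi(Y,U)=1$ when $U$ is the smallest $(j+1)$-polymer containing $Y$.

All other weights are zero. Thus $\sum_U\chi(Y,U)=1$. If $\chi(Y,U)\ne0$, then $U$ is connected and

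$$Y\subset U^*,\qquad|U|\le|Y|/2\quad\text{whenever }|Y|\ge2.\tag{2.7}$$

To check the last bound for large $Y$, traverse $Y$ by a walk of at most $2|Y|$ blocks. Any $L_j$ consecutive blocks of the walk meet at most $2^d$ blocks of scale $j+1$. So $|U|\le2^d(2|Y|/L_j+1)\le|Y|/2$.

Write $E_jF(\xi)=\mathbb EF(\xi+\zeta_j)$, and define

$$\Phi_j(K)(V)=\sum_{\{(Y_i,U_i)\}}\ \prod_i\chi(Y_i,U_i)\ E_j\prod_iK(Y_i).\tag{2.8}$$

The sum is over sets of pairs in which the $Y_i$ are connected and mutually non-touching, and $\bigcup_iU_i=V$.

If $V_1,V_2$ are different components of $V$, then $V_1^*$ and $V_2^*$ are more than $\frac45\ell_{j+1}$ apart. By the finite range property, the right side of (2.8) therefore factorizes over the components of $V$. The other properties in Definition 2 are inherited, by (2.3) and (2.7). So $\Phi_j(K)$ is an activity of scale $j+1$, and summing over $V$ gives

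$$\Xi(\Phi_j(K))=E_j\,\Xi(K).\tag{2.9}$$

By Lemma 2, each term of (2.8) has norm at most

$$\prod_i\chi(Y_i,U_i)\,2^{|Y_i|}\|K(Y_i)\|_j.\tag{2.10}$$

## 3. Localization and counterterms

**3.1)** Let $F(B,\xi)$ be defined on single $j$-blocks and have the properties in Definition 2. Suppose that

$$|F(B,\varphi+\psi)|\le\mathfrak f\,e^{\tilde Q_j^B(\nabla\varphi)}\tag{3.1}$$

for all admissible $\psi$. For $F=E_jK$ we may take $\mathfrak f=2A_j^{-1}\|K\|_j$.

Since $F(B,\cdot)$ is local and $n\ge4\ell_j$, we may regard its argument as a function on a cube of $\mathbb Z^d$, extended periodically. In particular we may differentiate $F(B,\cdot)$ along polynomials.

We decompose $F$ into charges, as in [9]. With $x_B$ the lowest corner of $B^+$, set

$$F_k(B,\xi)=e^{-i\kappa\xi(x_B)}\int_0^1F(B,\xi+bs)\,e^{-2\pi iks}ds,\qquad F(B,\xi)=\sum_ke^{i\kappa\xi(x_B)}F_k(B,\xi).$$

The function $F_k$ is invariant under adding real constants to $\xi$, and hence complex ones.

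If $|\psi|_{j,B}<1$, add to $\psi$ a constant which makes $\psi(x_B)=-i\,\mathrm{sign}(k)(\tau_j-\delta_j/2)$. The result is admissible, because $\varpi_j\le\delta_j/2$. Thus $F_k$ extends holomorphically to $|\psi|_{j,B}<1$, with

$$|F_k(B,\varphi+\psi)|\le\mathfrak f_k\,e^{\tilde Q_j^B(\nabla\varphi)},\qquad\mathfrak f_k=\mathfrak f\,e^{-|\kappa|(\tau_j-\delta_j/2)}.\tag{3.2}$$

By (2.6),

$$F_k(B+z,\xi)=e^{2\pi ik\omega_N\cdot z}F_k(B,\xi(\cdot+z)),\qquad z\in\ell_j\mathbb Z^d.\tag{3.3}$$

**3.2)** Define $\chi_0(x,B)=1_B(x)$ and $\chi_{j+1}(x,U)=\sum_B\chi_j(x,B)\chi(B,U)$. By induction $\chi_j(\cdot,B)$ is nonnegative, is supported within $\ell_j/8$ of $B$, and has sum $\ell_j^d$.

For a counterterm $v$, let $\iota_jv$ be the activity which vanishes on connected polymers with at least two blocks, and which on blocks equals

$$\iota_jv(B,\xi)=\sum_x\chi_j(x,B)\,v(\xi,x).$$

Then $\sum_B\chi(B,U)\,\iota_jv(B)=\iota_{j+1}v(U)$. We use the norms

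$$|v|_j=A_j\Big(\ell_j^d|v_0|+\nu_j\sum_{1\le|\alpha|\le r}\ell_j^{d/2+1-|\alpha|}|v_\alpha|+\nu_j^2|q|\Big),$$

which are nondecreasing in $j$.

We have $E_j\iota_jv=\iota_jT_jv$, where $T_j$ adds $\frac12\mathbb E[\nabla\zeta_j(0)\cdot q\nabla\zeta_j(0)]$ to $v_0$. By (2.1) this constant has norm at most $C\nu_j^{-2}|v|_j$. Hence

$$|T_j^{-1}v|_j\le2|v|_j.\tag{3.4}$$

**Lemma 3.** *There is a unique counterterm $\Pi_jF$ such that $\iota_j\Pi_jF(B,\cdot)$ and $F_0(B,\cdot)$ have, at $\xi=0$, the same value, the same first derivative along polynomials of degree at most $r$, and the same second derivative along linear functions. The map $\Pi_j$ is linear, $\Pi_j\iota_jv=v$, and*

$$\|\iota_jv\|_j\le C_0|v|_j,\qquad|\Pi_jE_jK|_j\le C_0\|K\|_j.\tag{3.5}$$

*Proof.* The first bound follows from $|\iota_jv(B,\xi)|\le CA_j^{-1}|v|_j(1+|\xi|_{j,B})^2$ and $Q_j^B(\nabla\varphi)\ge|\varphi|_{j,B}^2$.

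The value of $\iota_jv(B,\cdot)$ at $0$ is $\ell_j^dv_0$, and its second derivative along $t\cdot x$ is $\ell_j^d\,t\cdot qt$. These determine $v_0$ and $q$. Cauchy's estimate and (3.2) give $\ell_j^d|v_0|+\nu_j^2|q|\le C\mathfrak f$.

Let $\pi_\alpha(x)=\prod_i\binom{(x-x_B)_i}{\alpha_i}$. The first derivative along $\pi_\alpha$ is

$$\ell_j^dv_\alpha+\sum_{0<\alpha'<\alpha}O\big(\ell_j^{d+|\alpha|-|\alpha'|}\big)v_{\alpha'},$$

and $|\pi_\alpha|_{j,B}\le C\nu_j^{-1}\ell_j^{d/2-1+|\alpha|}$. This triangular system determines the $v_\alpha$, and induction gives $\nu_j\ell_j^{d/2+1-|\alpha|}|v_\alpha|\le C\mathfrak f$. By (3.3) the result does not depend on $B$. ∎

No counterterm is introduced for the charges $k\ne0$. We now show that they contract.

## 4. Small divisors and bounds for the expansion

**4.1)** The arithmetic condition enters only through the next lemma.

**Lemma 4.** *There is $j_1=j_1(d,J,\gamma,\beta_0)\ge1$ such that, if $j_1\le j<j_N$ and $0<|\kappa|\le j^3$, then*

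$$\|k\ell_j\omega_N\|\ge L_j^{-1/2},\qquad|\kappa|\,\varpi_{j+1}\le L_j^{-d-1}.\tag{4.1}$$

*Proof.* We have $|k|\le\sqrt{\beta_0}\,j^3$ and $\ell_j2^{-N}\le L_j^{-1}\le j^{-16}$. For large $j$ also $\log_2\ell_j\le j^2$. So (1.3) gives, for large $j$,

$$\|k\ell_j\omega_N\|\ge\gamma\beta_0^{-1/2}j^{-5}-\beta_0^{1/2}j^{-13}\ge j^{-8}\ge L_j^{-1/2}.$$

The second bound holds because $L_j$ grows only polynomially. ∎

Call the charges covered by Lemma 4 *low* at scale $j$, and all other nonzero charges *high*. In particular every nonzero charge is high for $j<j_1$.

For $y>0$ we have $\sum_{k\ne0}e^{-y|\kappa|}\le b/(\pi y)$. For $j\ge j_1$, a high charge also satisfies $e^{-\delta_j|\kappa|/4}\le e^{-\delta j/16}$. We can therefore fix $\delta=\delta(d,J,\gamma,\beta_0)$ so large that, for all $j$,

$$\sum_ke^{-\delta_j|\kappa|/2}\le1+(j+1)^2\le2L_j^{1/8},\qquad\sum_{k\text{ high}}e^{-\delta_j|\kappa|/2}\le L_j^{-d-1}.\tag{4.2}$$

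In the rest of this section we write $\ell,L,A$ for $\ell_j,L_j,A_j$.

**Lemma 5.** *Let $F$ satisfy (3.1) and $\Pi_jF=0$. For every $(j+1)$-block $U$,*

$$\Big\|\sum_B\chi(B,U)F(B)\Big\|_{j+1}\le C\,\mathfrak f\,L^{-3/8}.$$

*Proof.* Let $\xi=\varphi+\psi$ with $\psi$ $(j+1,U)$-admissible, and put $y=1+|\varphi|_{j+1,U}$. By locality we may assume that $\varphi$ is periodic, and work in $\mathbb Z^d$. The sum contains at most $CL^d$ blocks, all inside $U^*$. For each of them (2.3) gives

$$|\xi|_{j,B}\le2L^{-d/2}y,\qquad|\psi|_{j,B}\le\tfrac12.$$

For $x\in U^+$ we have

$$\mathfrak f_k\,|e^{i\kappa\xi(x)}|\le\mathfrak f_k\,e^{|\kappa|\tau_{j+1}}=\mathfrak f\,e^{-\delta_j|\kappa|/2}.\tag{4.3}$$

Let $p_k(B,\cdot)$ be the second order Taylor polynomial of $F_k(B,\cdot)$ at $0$. By (3.2), its multilinear coefficients have norm at most $C\mathfrak f_k$ with respect to $|\cdot|_{j,B}$.

For $s\in[0,1]$ and complex $z$ with $|z||\xi|_{j,B}<\frac12$, the bound (3.2) applies to $(s+z)\xi=s\varphi+(s\psi+z\xi)$. Cauchy's estimate for the third derivative then gives

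$$|F_k(B,\xi)-p_k(B,\xi)|\le C\mathfrak f_kL^{-3d/2}y^3e^{\tilde Q_j^B(\nabla\varphi)}.\tag{4.4}$$

It remains to estimate

$$\Sigma_k=\sum_B\chi(B,U)\,e^{i\kappa\xi(x_B)}p_k(B,\xi).$$

*Zero charge.* Let $\xi_m=\sum_{|\alpha|\le m}\nabla^\alpha\xi(x_B)\pi_\alpha$. All differences of $\xi-\xi_m$ of order at most $m$ vanish at $x_B$. Summing higher differences from that corner and using (2.3), we get

$$|\xi-\xi_m|_{j,B}\le CL^{-d/2-m}y,\qquad1\le m\le r.$$

Since $\Pi_jF=0$,

$$p_0(B,\xi)=DF_0(B,0)[\xi-\xi_r]+\tfrac12D^2F_0(B,0)[\xi-\xi_1,\xi+\xi_1].$$

As $r\ge(d+1)/2$, it follows that $|\Sigma_0|\le C\mathfrak fL^{-1/2}y^2$.

*High charges.* Directly from (4.3), $|\Sigma_k|\le C\mathfrak fL^dy^2e^{-\delta_j|\kappa|/2}$.

*Low charges.* Replace $e^{i\kappa\xi(x_B)}$ by $e^{i\kappa\xi(x_U)}$. Since $|\xi(x_B)-\xi(x_U)|\le\varpi_{j+1}y$, the bounds (4.1) and (4.3) show that this changes $\Sigma_k$ by at most $C\mathfrak fL^{-1}y^3e^{-\delta_j|\kappa|/2}$.

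Fix a block $B_0$. By (3.3), what remains is $e^{i\kappa\xi(x_U)}$ times

$$\sum_{z\in\ell\mathbb Z^d}e^{2\pi ik\omega_N\cdot z}\,\Upsilon(z),\qquad\Upsilon(z)=\chi(B_0+z,U)\,p_k(B_0,\xi(\cdot+z)).\tag{4.5}$$

By (4.1) there is a coordinate vector $e$ with $|e^{2\pi ik\ell\omega_N\cdot e}-1|\ge L^{-1/2}$. Let $\partial$ be the difference operator with step $\ell e$. For $m\le2d+2$, and for blocks $B$ within $C\ell$ of the support of $\chi(\cdot,U)$,

$$|\partial^m\chi(B,U)|\le CL^{-m},\qquad|\partial^m\xi|_{j,B}\le CL^{-d/2-m}y.$$

For the second bound, write factors $\partial$ as sums of $\ell$ unit differences for as long as the total order is at most $2d+3$. Bound each remaining factor $\partial$ by $2$, and apply (2.3).

The discrete Leibniz rule now gives $|\partial^{2d+2}\Upsilon|\le C\mathfrak f_kL^{-2d-2}y^2$, and this function is supported on at most $CL^d$ points. Summing by parts $2d+2$ times bounds (4.5) by

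$$CL^{d+1}\cdot L^d\cdot\mathfrak f_kL^{-2d-2}y^2=C\mathfrak f_kL^{-1}y^2.$$

Hence $|\Sigma_k|\le C\mathfrak fL^{-1}y^3e^{-\delta_j|\kappa|/2}$.

Sum these three estimates and the remainders (4.4), using (4.2). The result is at most $C\mathfrak fL^{-3/8}y^3\exp\tilde Q_j^{U^*}(\nabla\varphi)$. Since $y^3\le C\exp(|\varphi|_{j+1,U}^2)$, the lemma follows from (2.4). ∎

**4.2)** We can now bound a full step.

**Lemma 6.** *If $\|K\|_j\le L^{-2d-1}$, then*

$$\mathcal R_j(K):=\Phi_j(K)-\iota_{j+1}\Pi_jE_jK\qquad\text{satisfies}\qquad\|\mathcal R_j(K)\|_{j+1}\le CL^{-3/8}\|K\|_j.$$

*Proof.* We divide the terms of (2.8) into three classes. Fix a $(j+1)$-block $U_0$. If $\chi(Y,U)\ne0$ and $U\supset U_0$, then $Y$ meets $U_0^*$, which has at most $(2L)^d$ blocks.

*One pair, with $Y$ a block.* After subtracting $\iota_{j+1}\Pi_jE_jK$, we are left with the sum in Lemma 5 for $F=E_jK-\iota_j\Pi_jE_jK$. By Lemma 3, $\Pi_jF=0$ and $\mathfrak f\le CA^{-1}\|K\|_j$. These terms contribute at most $CL^{-3/8}\|K\|_j$.

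*One pair, with $|Y|\ge2$.* By (2.7),

$$A_{j+1}^{|U|}2^{|Y|}\le(2A_{j+1}^{1/2})^{|Y|}\le CA^{-1}A^{|Y|}.$$

By (2.10) these terms contribute at most $CL^dA^{-1}\|K\|_j=CL^{-1}\|K\|_j$.

*At least two pairs.* Put $\mathfrak z(U)=A_{j+1}^{|U|}\sum_Y\chi(Y,U)2^{|Y|}\|K(Y)\|_j$. Again by (2.7),

$$\bar{\mathfrak z}:=\max_{U_0}\sum_{U\supset U_0}\mathfrak z(U)e^{|U|}\le CL^d\|K\|_j.$$

Drop the non-touching constraint on the $Y_i$. The $U_i$ have connected union, so they carry a spanning tree of touching polymers, rooted at one that contains $U_0$.

Sum over the polymers starting from the leaves. A vertex $U$ with $s$ children produces the factor $(3^d|U|)^s/s!\le3^{ds}e^{|U|}$. There are at most $4^m$ rooted plane trees with $m$ vertices. So these terms contribute at most

$$\sum_{m\ge2}(4\cdot3^d\,\bar{\mathfrak z})^m\le CL^{2d}\|K\|_j^2\le CL^{-1}\|K\|_j.\qquad∎$$

## 5. Proof of Proposition 1

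**5.1)** The product in (1.9) equals $\Xi(K_0[v],\varphi)$, where

$$K_0[v](X,\xi)=\prod_{B\subset X}\Big(e^{\iota_0v(B,\xi)}\prod_{x\in B}\big(1+u(\xi(x)+b\,\omega_N\cdot x)\big)-1\Big).$$

This is an activity of scale $0$. There is $C_1=C_1(d,J,\gamma,\beta_0)$ such that, for small $\varepsilon$ and $|v|_0$,

$$\|K_0[v]-\iota_0v\|_0\le C_1(\varepsilon+|v|_0^2).\tag{5.1}$$

Indeed, by (1.6) and $|e^z-1-z|\le|z|^2e^{|z|}$, the factor of a block $B$ differs from $\iota_0v(B)$ by $O(\varepsilon+|v|_0^2)\exp(|\varphi|_{0,B}^2)$. A polymer with $m\ge2$ blocks thus has norm $O(\varepsilon+|v|_0)^m$. At most $C^m$ connected polymers of that size contain a given block, and (5.1) follows.

Let $K_{j+1}=\Phi_j(K_j)$, starting from $K_0[v]$. The constant mode of $\zeta_j$ can be absorbed in the uniform variable $\theta$. So Lemma 1 and (2.9) give

$$W_{N,N'}(g)=\mathbb E\,\Xi(K_j,\theta+\phi_j+g),\qquad j\le j_N.\tag{5.2}$$

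Moreover $\Xi(K_j)>0$ on real fields, because $1+u>0$ on the real axis (Appendix A2).

**5.2)** We choose $v$ by a fixed point argument, with $N'=N$. Let $\varepsilon_1=2C_1\varepsilon$. Consider the compact convex set of sequences of counterterms

$$\mathcal B=\big\{(v^j)_{0\le j\le j_N}:\ |v^j|_j\le4C_0\varepsilon_14^{-j}\big\}.$$

Given such a sequence, use the matrix $q$ of $v^0$ to define all the covariances. Set

$$R_0=K_0[v^0]-\iota_0v^0,\qquad R_{j+1}=\mathcal R_j(\iota_jv^j+R_j).$$

We claim that

$$\|R_j\|_j\le\varepsilon_14^{-j},\qquad\|\iota_jv^j+R_j\|_j\le(4C_0^2+1)\varepsilon_14^{-j}\le L_j^{-2d-1}.\tag{5.3}$$

The last inequality holds for all $j$ when $\varepsilon$ is small, since $L_j$ grows polynomially. The first holds for $j=0$ by (5.1), and it implies the second by (3.5). Lemma 6 propagates it, provided $CL_0^{-3/8}(4C_0^2+1)\le\frac14$. This condition on $J$ involves only $d$.

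Define a new sequence by $\bar v^{j_N}=0$ and

$$\bar v^j=T_j^{-1}\big(v^{j+1}-\Pi_jE_jR_j\big),\qquad j<j_N.$$

By (3.4), (3.5) and (5.3), $|\bar v^j|_j\le2(C_0+C_0)\varepsilon_14^{-j}$. So this defines a map of $\mathcal B$ into itself.

The map is continuous. It is built from finitely many sums, products, Cauchy integrals and Gaussian integrals. In the latter write $\zeta_j=S_j^{1/2}z$. By (2.1) and (2.5), the integrands are bounded by a constant times $e^{|z|^2/4}$, uniformly on $\mathcal B$ and locally uniformly in $\xi$. Dominated convergence therefore applies at each step.

Brouwer's theorem provides a fixed point. At that point

$$v^{j+1}=T_jv^j+\Pi_jE_jR_j=\Pi_jE_j(\iota_jv^j+R_j).$$

Thus $K_j=\iota_jv^j+R_j$ satisfies $K_{j+1}=\Phi_j(K_j)$ and $K_0=K_0[v^0]$. We take $v^{(N)}=v^0$.

**5.3)** At scale $j=j_N$ the torus has at most $(4L_j)^d$ blocks. By (1.12) and (2.5), $Q_j^X(\nabla g_N)$ is bounded uniformly in $X$ and $N$. Using $Q(w+w')\le2Q(w)+2Q(w')$, (2.5) and (5.2), we find

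$$|W_{N,N}(g_N)-1|\le\mathrm{const}\cdot\Big(\exp\big((4L_j)^d\|K_j\|_j\big)-1\Big).$$

By (5.3) this tends to zero as $N\to\infty$. ∎

## 6. Proof of Proposition 2

**6.1)** First we check that the bounds (5.3) remain valid for the flow started from $v^{(N)}$ on a torus of side $2^{N'}\ge2^N$.

For $j<j_N$, the function $E_jK_j(B)$ involves only the restrictions of $\zeta_0,\dots,\zeta_j$ to a cube of side $2\ell_j$ around $B$. By Lemma 1, their laws do not depend on $N'$. Hence $\Pi_jE_jK_j=v^{j+1}$ on all these tori. The bounds on $R_j=K_j-\iota_jv^j$ follow by the same induction as before.

Let $\mathfrak n=(2^{N'}/\ell_j)^d$ be the number of $j$-blocks. The constant vector field $t$ satisfies $H_j^B(t)\le1$. By (2.5), $\mathbb E\exp Q_j^X(t+\nabla\phi_j)\le4^{|X|}$. Therefore (5.2) gives

$$W_{N,N'}(t\cdot x)\le\exp(\mathfrak n\|K_j\|_j).\tag{6.1}$$

**6.2)** The lower bound uses two known results.

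*Gaussian correlation inequality* [21]. For a centred Gaussian measure on a finite dimensional space, the probability of a finite intersection of closed symmetric convex sets is at least the product of their probabilities.

*Cluster expansion* [15], [11, Theorem 5.4]. Suppose that weights $z(Y)$ on connected polymers satisfy $\sum_{Y\text{ touching }X}|z(Y)|e^{|Y|}\le|X|$ for every connected $X$. Then the partition function $\Xi$ of non-touching polymers is nonzero, and $|\log\Xi|\le\sum_Y|z(Y)|e^{|Y|}$.

Let $\Omega$ be the event that $H_j^B(\nabla\phi_j)\le c_0^{-1}(d+1)\log L_j$ for every block $B$. Each of these conditions is symmetric and convex. By (2.1), each fails with probability at most $2L_j^{-d-1}$. So

$$\mathbb P(\Omega)\ge(1-2L_j^{-d-1})^{\mathfrak n}\ge\exp(-4\mathfrak nL_j^{-d-1}).$$

On $\Omega$, the first bound in (2.5) gives $Q_j^X(t+\nabla\phi_j)\le|X|\log L_j$, since $J$ is large. As $eL_j\le A_j$, summing over connected polymers we obtain

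$$\sum_{Y\supset B}|K_j(Y,\theta+\phi_j+t\cdot x)|\,e^{|Y|}\le\|K_j\|_j\le3^{-d}.$$

The cluster expansion therefore gives $\Xi(K_j)\ge\exp(-\mathfrak n\|K_j\|_j)$ on $\Omega$. Outside $\Omega$ the integrand of (5.2) is positive. Hence

$$W_{N,N'}(t\cdot x)\ge\exp\big(-\mathfrak n\|K_j\|_j-4\mathfrak nL_j^{-d-1}\big).$$

Together with (6.1) and (5.3), this proves (1.13). ∎

## Appendix A1. The density of admissible tilts

Multiplication by a nonzero integer preserves Lebesgue measure on $\mathbb R^d/\mathbb Z^d$. The measure of $[0,1)^d\setminus M(\gamma)$ is therefore at most

$$\sum_{k,s\ge1}\Big(\frac{2\gamma}{ks}\Big)^d\le(2\gamma)^d\Big(\sum_{k\ge1}k^{-3}\Big)^2<2(2\gamma)^d.$$

## Appendix A2. Proof of (1.10) and (1.11)

For tilt $\omega'$ the function $y=b(h-\omega'\cdot x)$ is periodic, and

$$\beta\sum_x|\nabla h(x)|^2=(y,\Delta y)+\beta n^d|\omega'|^2.$$

Let $\tilde\Delta=\Delta(1-\rho\Delta)^{-1}$. For $f$ of mean zero put $\tilde f=(1-\rho\Delta)^{-1}f$. Gaussian integration in each Fourier mode gives

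$$e^{(f,y)-\frac12(y,\Delta y)}=c\,e^{-\frac\rho2(f,\tilde f)}\int_{\mathbb R^\Lambda}e^{-|y-\varphi|^2/(2\rho)}\,e^{(\tilde f,\varphi)-\frac12(\varphi,\tilde\Delta\varphi)}\,d\varphi,$$

with $c$ independent of $y$ and $f$.

The resulting joint measure is invariant under $(h,\varphi)\mapsto(h+1,\varphi+b)$. We may thus replace the condition $h(0)\in[0,1)$ by the condition that the mean $\theta$ of $\varphi$ lies in $[0,b)$. The integrals over the $h(x)$ then factorize. Each is computed from

$$\frac b{\sqrt{2\pi\rho}}\int e^{-(bh-z)^2/(2\rho)}\lambda(dh)=1+u(z),\qquad z=\varphi(x)+b\,\omega'\cdot x,$$

which follows by comparing Fourier coefficients. In particular $1+u>0$ on the real axis.

For periodic $\varphi$,

$$\sum_xv(\varphi+t\cdot x,x)=n^d\big(v_0+\mathbf v\cdot t+\tfrac12t\cdot qt\big)+\tfrac12(\nabla\varphi,q\nabla\varphi).$$

Multiply and divide the integrand by the exponential of this expression. The Gaussian part then has inverse covariance $\tilde\Delta+\nabla^*q\nabla=G^{-1}$. Taking $f=0$ gives (1.10). Taking $t=0$ and translating $\varphi$ by $G\tilde f=\Gamma^{-1}f$ gives (1.11).

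## Appendix A3. Proof of Lemma 2

Monotonicity and $Q_j^X\le\tilde Q_j^X$ are immediate from (2.4). Iterating (2.4) gives

$$Q_j^X(w)\le\sup_{z_0,\dots,z_{j-1}}\Big[\sum_{i\le j}c_*\nu_i^{-2}H_i^\Lambda\Big(w+\sum_{i\le m<j}\nabla S_m^{1/2}z_m\Big)-\frac12\sum_m|z_m|^2\Big].$$

At nonzero momenta $\sum_{i\le m<j}S_m\le G_i$. The Cauchy–Schwarz inequality in Fourier space and (2.1) therefore yield

$$H_i^\Lambda\Big(\sum_{i\le m<j}\nabla S_m^{1/2}z_m\Big)\le C\sum_m|z_m|^2.$$

Since $\sum_i\nu_i^{-2}\le2/J$, for large $J$ the terms in $z_m$ are absorbed by $-\frac12\sum_m|z_m|^2$. Thus

$$Q_j^X(w)\le2c_*\sum_{i\le j}\nu_i^{-2}H_i^\Lambda(w)\le CJ^{-1}H_j^\Lambda(w).\tag{A3.1}$$

In particular $Q_j^X(\nabla S_j^{1/2}z)\le|z|^2/8$. So $\tilde Q_j^X$ is a finite quadratic form, and completing the square gives

$$\mathbb E\,e^{Q_j^X(w+\nabla\zeta_j)}=e^{\tilde Q_j^X(w)}\,\mathbb E\,e^{Q_j^X(\nabla\zeta_j)}.\tag{A3.2}$$

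Passing from $Q_j^X$ to $\tilde Q_j^X$ does not enlarge the set of sites on which the form depends. Locality follows by induction, since $3d+2\le\ell_0/12$.

Additivity is also proved by induction. Let $U_1,U_2$ be non-touching $(j+1)$-polymers. The form of $U_1^*\cup U_2^*$ is $Q_j^{U_1^*}+Q_j^{U_2^*}$. The two summands involve independent parts of $\zeta_j$, so (A3.2) factorizes. Hence $\tilde Q_j$ is additive on these sets, and $Q_{j+1}$ is additive on $U_1\cup U_2$.

Choose a cutoff $\varrho$ which equals $1$ within distance $\ell_j/3$ of $X$, vanishes beyond distance $\ell_j/2$, and satisfies $|\nabla^\alpha\varrho|\le C\ell_j^{-|\alpha|}$ for $|\alpha|\le3d+2$. By locality, (A3.1) and the Leibniz rule,

$$Q_j^X(w)=Q_j^X(\varrho w)\le CJ^{-1}H_j^{\hat X}(w).$$

This is the first bound in (2.5). For large $J$ it gives $2Q_j^X\le3^{-d}c_0H_j^{\hat X}$. Since $|\hat X|\le3^d|X|$, the other two bounds follow from (2.1), Jensen's inequality and (A3.2). ∎
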